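\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Hy}{\mathrm{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ssu}{\mathit{ss}}
\newcommand{\ssr}{\widetilde{\mathit{ss}}}
\newcommand{\ar}{\widetilde{\alpha}}
\newcommand{\Cr}{\widetilde{C}}
\DeclareMathOperator{\Hom}{Hom}
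\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cl}{cl}

\title{Valuations of Lee classes and the independence of Rasmussen invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the slice-torus invariants $\ssr_c$ of Sano and Sato from prime elements to arbitrary real valuations. For each prime $p$ this yields a piecewise linear path of slice-torus invariants from $s^\QQ$ to $s^{\FF_p}$, and every $\ssr_c$ lies on one of these paths. By estimating the invariants on twisted Whitehead doubles of torus knots, we prove that the Rasmussen invariants of all characteristics are linearly independent, and that each path spans an infinite-dimensional space modulo all the $\ssr_c$. We also prove that the unreduced invariant $\ssu_p$ is not slice-torus for any odd prime $p$. No computer calculation is used.
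\end{abstract}

\section{Introduction}

Rasmussen \cite{Ras} extracted a concordance homomorphism $s$ from Lee's deformation of Khovanov homology, and used it to reprove the Milnor conjecture. The construction works over any field $F$, and the result $s^F$ depends only on the characteristic \cite{MTV}. The properties responsible for the Milnor conjecture have been singled out as follows \cite{Liv,Lew14}.

\begin{definition}
A homomorphism $\nu$ from the smooth concordance group $\mathcal{C}$ to $\RR$ is \textit{slice-torus} if $|\nu| \leq 2g_4$, and $\nu(T_{a,b}) = (a-1)(b-1)$ for all positive torus knots.
\end{definition}

Sano and Sato \cite{SS} attached a slice-torus invariant $\ssr_c$ to every prime element $c$ of a principal ideal domain $R$, by counting how often $c$ divides the reduced Lee class. The pair $(F[H], H)$ gives $s^F$. How large this family is has been unclear, even for the Rasmussen invariants themselves. Computer calculations show that $s^{\FF_p} \neq s^\QQ$ for $p = 2$ \cite{LS} and for a few more small primes \cite{LZ,Sch}, and they suggest that Whitehead doubles of $T_{p,p+1}$ should give examples for all $p$. The invariants $s^F$ are independent on the algebraically defined local equivalence groups of \cite{DLS,Lew24}, and Lipshitz \cite{Lip} has recently found infinitely many further homomorphisms on those groups. To our knowledge, however, only finitely many of these homomorphisms were known to be independent on knots.

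We first enlarge the family. Let $\cO$ be the valuation ring of a field with a valuation $v$ taking values in $\RR \cup \{\infty\}$, and let $c \in \cO$ satisfy $v(c) = 1$. For a knot diagram $D$, let $d_v(D)$ be the valuation of the reduced Lee class modulo torsion, $w(D)$ the writhe, and $r(D)$ the number of Seifert circles.

\begin{theorem}\label{thm:family}
The number
\[
    \ssr_v(K) = 2d_v(D) + w(D) - r(D) + 1
\]
is a slice-torus invariant of the knot $K$ represented by $D$. It depends only on the restriction of $v$ to $\ZZ$. Denote it by $\ssr_{p,t}$ when $v(p) = t \in [0,\infty]$ and $v$ vanishes on all other primes. Then $t \mapsto \ssr_{p,t}(K)$ is continuous and piecewise linear, equals $s^\QQ(K)$ at $t = 0$, and equals $s^{\FF_p}(K)$ for large $t$ and for $t = \infty$.
\end{theorem}

The invariants of \cite{SS} are exactly those with $t \in \{0, 1, 2, \ldots, \infty\}$. The use of real valuations follows Kronheimer and Mrowka \cite{KM}, and the parameter $t$ plays the same role as in the invariant $\Upsilon$ of \cite{OSS}. The main result of this paper shows that the family is large, both across the primes and at each single prime.

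\begin{theorem}\label{thm:indep}
$ $
\begin{enumerate}
\item For every non-empty finite set $\Sigma$ of primes there is a knot of genus one with $s^F = 2$ if $\operatorname{char} F \in \Sigma$, and $s^F = 0$ otherwise. Hence $s^\QQ, s^{\FF_2}, s^{\FF_3}, s^{\FF_5}, \ldots$ are linearly independent, and
\[
    \tfrac12 \bigl(s^\QQ, (s^{\FF_p} - s^\QQ)_p\bigr) \colon \mathcal{C} \longrightarrow \ZZ \oplus \bigoplus_p \ZZ
\]
is a split surjection.
\item For every prime $p$ and every $0 < t < 1$, the invariant $\ssr_{p,t}$ is not a linear combination of Rasmussen invariants.
\item There are positive integers $N_p$ such that the invariants $\ssr_{p,1/(mN_p)}$, for all primes $p$ and all $m \geq 1$, are linearly independent modulo the span of all the invariants $\ssr_c$ of \cite{SS}.
\end{enumerate}
\end{theorem}

The knots are of the kind proposed in \cite{LZ,Sch}, but with many more twists. Write $W_f(J)$ for the $f$-twisted Whitehead double of $J$ with positive clasp, so that the unknot $U$ has $W_0(U) = U$ and $W_{-1}(U) = T_{2,3}$.

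\begin{theorem}\label{thm:estimate}
For each $n \geq 1$ there is an integer $\kappa \geq 0$ such that, for all $j > \kappa$, all $k \geq j + \kappa$ and all $v$,
\[
    2\min\{1, (j-\kappa)\,v(n)\}
    \ \leq\ \ssr_v\bigl(W_{kn^2-j}(T_{n,kn+1})\bigr)
    \ \leq\ 2\min\{1, j\,v(n)\}.
\]
\end{theorem}

The coefficient $n$ arises as follows. Infinitely many full twists converge to Rozansky's projector \cite{Roz}, which carries a periodicity operator in the sense of Eisenbud \cite{Eis}. The band of the Whitehead double carries such an operator too. Since the band runs $n$ times through the twist region, the first operator is $n$ times the second. This gives the upper bound. The lower bound holds because the first operator is eventually injective in the relevant degrees.

The same argument applies to the unreduced invariant $\ssu_c$ of \cite{Sano}. For $R = \ZZ$, it is shown in \cite{SS} that $\ssu_2$ is slice-torus and, by computer, that $\ssu_3$ is not. We settle the remaining primes.

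\begin{theorem}\label{thm:unred}
For every odd prime $p$ there is a knot $K$ whose mirror $K^*$ satisfies $\ssu_p(K) + \ssu_p(K^*) = 2$. In particular, $\ssu_p$ is not slice-torus.
\end{theorem}

We do not determine all linear relations among the $\ssr_{p,t}$. In particular, the question of \cite{SS} whether $\ssr_p = s^{\FF_p}$ on knots remains open; see Section~\ref{sec:questions}.

Section~\ref{sec:kh} collects the facts we need about Lee classes and tangles. Theorem~\ref{thm:family} is proved in Section~\ref{sec:inv}. Section~\ref{sec:twist} treats full twists and the periodicity operator. Theorems~\ref{thm:estimate} and~\ref{thm:indep} are proved in Section~\ref{sec:wh}, and Theorem~\ref{thm:unred} in Section~\ref{sec:unred}.

\section{Khovanov homology}\label{sec:kh}

\subsection{Lee classes}

Put
\[
    \Bbbk = \ZZ[H], \qquad A = \Bbbk[X]/(X^2 - HX), \qquad y = 2X - H,
\]
where $H$ and $X$ have quantum degree $-2$. The Bar-Natan complex $C(D)$ of a pointed diagram $D$ is a bigraded complex of free $A$-modules. For the unknot it is $A$, generated in quantum degree $1$. The reduced complex $\Cr(D)$ is $C(D)/XC(D)$ with quantum degrees lowered by $1$.

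Given an integral domain $R$ and $0 \neq c \in R$, we write $C_c(D)$ and $\Cr_c(D)$ for the complexes obtained by base change along $H \mapsto c$. They contain the Lee cycles $\alpha(D), \beta(D)$ and the reduced Lee cycle $\ar(D)$, respectively, all in homological degree $0$. Over $\Bbbk$, the cycle $\ar(D)$ has quantum degree $w(D) - r(D) + 1$. The cycles $\alpha(D)$ and $\beta(D)$ are eigenvectors of $X$, with eigenvalues $0$ and $c$ in some order.

\begin{proposition}[{\cite[Sections 2 and 3]{SS}}]\label{prop:lee}
Let $D, D'$ be pointed knot diagrams.
\begin{enumerate}
\item After inverting $c$, the homology of $C_c(D)$ has basis $\alpha(D), \beta(D)$, and that of $\Cr_c(D)$ has basis $\ar(D)$.
\item A connected oriented cobordism of genus $g$ induces a chain map $\Cr_c(D) \to \Cr_c(D')$. After inverting $c$, it sends the class $\ar(D)$ to $\pm c^i \ar(D')$, where
$2i = w(D') - w(D) - r(D') + r(D) + 2g$.
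\item There is an isomorphism $\Cr_c(D \# D') \cong \Cr_c(D) \otimes \Cr_c(D')$ taking $\ar(D \# D')$ to $\ar(D) \otimes \ar(D')$.
\item The complex $C_c(D^*)$ of the mirror is dual to $C_c(D)$, with
$\langle \alpha(D), \alpha(D^*) \rangle = \pm c^{r(D)}$ and $\langle \beta(D), \alpha(D^*) \rangle = 0$.
\end{enumerate}
\end{proposition}

\subsection{Tangles and arc algebras}\label{subsec:tangles}

We use Bar-Natan's category of crossingless diagrams and dotted cobordisms \cite{BN} for the Frobenius algebra $A$. Complexes are bounded above and finitely generated in each homological degree. We identify an oriented tangle diagram with its complex. Tangles run horizontally. We write $YY'$ for concatenation, $Y \sqcup Y'$ for vertical stacking, and $\one$ for an identity tangle. The complex $Y(h,q)$ is $Y$ with homological degrees raised by $h$ and quantum degrees by $q$.

We use two standard facts. First, if $x, x'$ are the dots on the two sides of a crossing along one strand, then $x \simeq H - x'$ \cite[Section 3.1]{SS}. So a dot can be moved past an even number of crossings, up to homotopy. Second, the graded pieces of a filtered complex can be replaced by homotopy equivalent complexes without changing its homotopy type. This is the homological perturbation lemma; all our filtrations are finite in each homological degree.

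The \textit{through-degree} of a crossingless diagram is the number of arcs joining its left side to its right side. A complex is \textit{split} if all its terms have through-degree $0$.

Let $B = \bigoplus_{a,b} \Hom(a,b)$ be the arc algebra \cite{Kho}, the sum running over crossingless matchings of $2n$ points. We also write $a$ for the idempotent of a matching $a$, and $\bar a$ for its reflection. A complex $Y$ with an even number of endpoints on each side gives a complex of bimodules $\cF(Y) = \bigoplus_{a,b} C(\bar a Y b)$, graded so that $\cF(\one) = B$. Up to a shift, $\cF(a \bar b)$ is the projective bimodule $Ba \otimes_\Bbbk bB$. Moreover
\[
    \Hom(S, Y) = \Hom(\cF S, \cF Y) \quad \text{when $S$ is split},
\]
since for $S = a\bar b$ both sides are a shift of $C(\bar a Y b)$.

Call a map $S \to Y$ a \textit{split resolution} if $S$ is split and $\cF S \to \cF Y$ is a quasi-isomorphism. Split resolutions are thus projective resolutions of bimodules. They exist and are unique up to homotopy, and any map from a split complex to $Y$ lifts to $S$, uniquely up to homotopy.

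\begin{definition}[\cite{Roz}]
\textit{Rozansky's projector} $P_{2n} \to \one$ is a split resolution of the identity on $2n$ strands, chosen in homological degrees $\leq 0$. Its cone is denoted $Z_{2n}$.
\end{definition}

For a matching $b$, the complex $\cF(Z_{2n}b)$ is an acyclic bounded above complex of projective modules. Hence $Z_{2n} b \simeq 0$, and $Z_{2n}$ annihilates split complexes on either side. If $U$ is a diagram consisting of one turnback and $2n-2$ through strands, then $P_{2n}U$ and $UP_{2n-2}$ are both split resolutions of $U$. Therefore
\begin{equation}\label{eq:Zcup}
    Z_{2n}U \simeq UZ_{2n-2}, \qquad Z_0 \simeq 0,
\end{equation}
and likewise for turnbacks on the other side.

On two strands, let $e$ be the pair of turnbacks, with dots $x_L$ and $x_R$ on the left and right arcs. Then $P_2$ is the complex
\[
    E = \Bigl[\ \cdots \xrightarrow{x_L - x_R} e(-2,-5) \xrightarrow{x_L + x_R - H} e(-1,-3) \xrightarrow{x_L - x_R} e(0,-1)\ \Bigr],
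\]
and the map $\varepsilon \colon E \to \one$ is the saddle. Let $E_j \subset E$ be the subcomplex in homological degrees $\geq -2j-1$. Let $Q$ be the left-handed full twist on two oppositely oriented strands; its two crossings are positive. Delooping and Gaussian elimination give the familiar complex of a twist region,
\begin{equation}\label{eq:twist}
    Q^{j+1} \simeq \Cone(\varepsilon \colon E_j \to \one)(2j+2,\, 4j+4) \qquad (j \geq 0).
\end{equation}

\section{The invariant $\ssr_v$}\label{sec:inv}

\subsection{Definition and properties}

Let $(\cO, v, c)$ be as in the introduction. Matrices over $\cO$ have Smith normal forms. So by Proposition~\ref{prop:lee}(1), for a knot diagram $D$ the complex $\Cr_c(D)$ is the direct sum of one copy of $\cO$ in degree $0$ and of complexes $\cO \xrightarrow{a} \cO$ with $a \neq 0$.

\begin{definition}
Let $\zeta$ generate $\Hy^0(\Cr_c(D))/\Tor \cong \cO$, and write $\ar(D) = a\zeta$. We put $d_v(D) = v(a)$.
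\end{definition}

The proof of the next statement follows the one given for $\ssr_c$ in \cite{SS}.

\begin{proposition}\label{prop:st}
$\ssr_v$ is a slice-torus invariant.
\end{proposition}

\begin{proof}
An $\cO$-linear map cannot lower valuations. So a cobordism as in Proposition~\ref{prop:lee}(2) gives $d_v(D) \leq d_v(D') + i$. Reversing it as well, we see that the values of $\ssr_v$ on $D$ and $D'$ differ by at most $2g$. This proves invariance, concordance invariance and the genus bound, since the value on the crossingless unknot is $0$.

By the above decomposition and Proposition~\ref{prop:lee}(3), $d_v$ is additive under connected sum. So are $w$ and $r - 1$. Finally, for a positive diagram, $\ar(D)$ lies in the lowest homological degree and one of its coordinates is $\pm 1$. Hence $d_v(D) = 0$, which gives the required value on torus knots.
\end{proof}

\subsection{Classification of $\ssr_v$}

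For a non-zero principal ideal $I \subset \cO$, let $v(I)$ be the valuation of a generator.

\begin{lemma}\label{lem:lambda}
Let $\lambda \colon \Cr(D) \to \Bbbk$ be a homogeneous chain map that sends elements of bidegree $(0,\ell)$ to integers and is onto in homology after inverting $H$. Let $I \subset \cO$ be the set of values of $\lambda$ on the cycles of $\Cr_c(D)$ of degree $0$. Then
\[
    \ssr_v(K) = \ell - 2v(I).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:lee}(1), $\lambda(\ar)$ is a unit of $\ZZ[H^{\pm 1}]$. So $\lambda(\ar) = \pm H^m$, where $\ell - 2m = w - r + 1$. Over $\cO$, the map $\lambda$ kills torsion classes, and therefore $\lambda(\zeta)$ generates $I$. Thus $m = d_v(D) + v(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
In view of Proposition~\ref{prop:st}, only the dependence on $v$ remains. After inverting $H$, the complex $\Cr(D)$ is homotopy equivalent to $\ZZ[H^{\pm1}]$. Clearing denominators gives a map $\lambda$ as in Lemma~\ref{lem:lambda}. It also follows that the rank $\rho$ of the differential $d^0$ over the fraction field of $\cO$ does not depend on $\cO$. Putting $d^0$ in Smith normal form shows that
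\begin{equation}\label{eq:minors}
    v(I) = \min v\Bigl(\text{$(\rho+1)$-minors of } \tbinom{d^0}{\lambda}\Bigr) - \min v\bigl(\text{$\rho$-minors of } d^0\bigr).
\end{equation}
In homogeneous bases over $\Bbbk$, every minor is a monomial $mH^i$ with $m \in \ZZ$, and its valuation is $v(m) + i$. Hence $\ssr_v$ depends only on $v|_\ZZ$.

The integers of positive valuation form a prime ideal. So $v|_\ZZ = t\,v_p$ for some prime $p$ and some $t \in [0,\infty]$, where $v_p$ is the $p$-adic valuation and $\infty \cdot 0 = 0$. Every finite $t$ is realized on $\QQ(H)$ by $v(\sum m_i H^i) = \min_i (t\,v_p(m_i) + i)$. The values $t = 0$ and $t = \infty$ are realized by the $H$-adic valuations of $\QQ(H)$ and $\FF_p(H)$, which give $s^\QQ$ and $s^{\FF_p}$ by \cite[Theorem 2]{SS}.

Formula \eqref{eq:minors} is continuous and piecewise linear in $t$. Both minima are finite at $t = \infty$, so each list of minors contains one with $p \nmid m$. For large $t$ only such minors attain the minima, and the value is the one at $t = \infty$.
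\end{proof}

\begin{remark}\label{rem:class}
If $c$ is a prime element of a principal ideal domain $R$, then $\ssr_c = \ssr_v$ for $\cO = R_{(c)}$. Thus $\ssr_c$ is determined by the characteristic $p$ of $R/(c)$ and the number of times $c$ divides $p$. This includes the ramified case, which is left out of the classification in \cite[Section 4]{SS}. Formula \eqref{eq:minors} also shows that, for a fixed knot, $s^{\FF_p} = s^\QQ$ for all but finitely many $p$.
\end{remark}

\section{Full twists and periodicity}\label{sec:twist}

\subsection{Full twists}

The results of this subsection are variations on those of Rozansky \cite{Roz}; see also \cite{MMSW}. We include proofs, because we work over $\Bbbk$ and need a bound on quantum degrees.

Let $\Omega_m$ be the right-handed full twist on $m$ strands, of which $\lceil m/2 \rceil$ are oriented one way and $\lfloor m/2 \rfloor$ the other way. As a bigraded complex, it does not depend on which strands are chosen. The identity diagram occurs once in its cube of resolutions. Counting positive and negative crossings, we find that it lies in bidegree
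\[
    \omega_m = (h_m, q_m) =
    \begin{cases}
        \bigl(-\frac{m^2}{2},\ -\frac{m(m+2)}{2}\bigr) & \text{for even $m$},\\[3pt]
        \bigl(-\frac{m^2-1}{2},\ -\frac{(m-1)(m+3)}{2}\bigr) & \text{for odd $m$}.
    \end{cases}
\]
Note that $h_m \leq -2$ for $m \geq 2$, and that $q_m \geq \frac32 h_m$ for odd $m$. A turnback $U$ slides through the twist, so
\begin{equation}\label{eq:Ocup}
    \Omega_m U \simeq U\Omega_{m-2}.
\end{equation}

\begin{lemma}\label{lem:bounds}
For each $m$ there is a constant $\kappa$ with the following property. For all $k \geq 0$, the complex $\Omega_m^k$ is homotopy equivalent to a bounded complex whose terms $D(h,q)$ are diagrams without closed circles and satisfy:
\begin{enumerate}
\item $h \leq \kappa - 2k$ if $D$ has through-degree at least $2$;
\item $q \geq \frac32 h - \kappa$ if $m$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m$, the cases $m = 0, 1$ being trivial. The complex $\Omega_m$ is an iterated cone of $\one(\omega_m)$ and finitely many shifted diagrams $UU'$. Here $U$ is a product of turnbacks from $m$ to $m'$ strands, $U'$ goes back to $m$ strands, and $m' < m$ has the parity of $m$.

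Expand the last factor of $\Omega_m^k$ in this way, and repeat with the term $\Omega_m^{k-1}(\omega_m)$. By \eqref{eq:Ocup}, $\Omega_m^k$ is equivalent to an iterated cone of $\one(k\omega_m)$ and of complexes $U\Omega_{m'}^l U'$ with $0 \leq l < k$. The latter are shifted by $(k-1-l)\omega_m$ plus an amount bounded independently of $k$ and $l$. Apply the induction hypothesis to $\Omega_{m'}^l$ and deloop. Composition with $U$ and $U'$ does not raise the through-degree, so both claims follow from the two inequalities for $\omega_m$.
\end{proof}

\begin{lemma}\label{lem:trivial}
Let $Y = \Omega_{2n}^k$ or $Y = \Omega_{2n-1}^k \sqcup \one$. Then $\cF(Y) \cong B$ in the derived category of graded $B$-bimodules.
\end{lemma}

\begin{proof}
For every matching $b$, the tangle $Yb$ is isotopic to $b$. Hence the homology of $\cF(Y)$ lies in degree $0$, and it is $B$ with the right action twisted by a graded algebra endomorphism $\sigma$ that fixes the idempotents. Each strand of $Y$ meets an even number of crossings, so $\sigma$ fixes the dots.

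The module $aBb$ is generated over the dots and $\Bbbk$ by the undotted cobordism $1_{ab}$, which spans its top quantum degree. Thus $\sigma(1_{ab}) = \epsilon_{ab} 1_{ab}$ with $\epsilon_{ab} \in \ZZ$ and $\epsilon_{aa} = 1$. The product $1_{ab} 1_{bb'}$ is non-zero. Indeed, at $H = 1$ the element $X$ is an idempotent with $\Delta X = X \otimes X$, so the component of the product with all circles labelled by this idempotent is non-zero. It follows that $\epsilon_{ab}\epsilon_{bb'} = \epsilon_{ab'}$. Therefore $\epsilon_{ab} = \epsilon_a \epsilon_b$ for suitable signs $\epsilon_a$, and $\sigma$ is inner.
\end{proof}

From now on we fix $n$ and write $P$, $Z$, $\Omega$ for $P_{2n}$, $Z_{2n}$, $\Omega_{2n}$.

\begin{proposition}\label{prop:approx}
For each $k \geq 0$ there is a chain map $\pi_k \colon P \to \Omega^k$ with cone $Z\Omega^k$. This cone is homotopy equivalent to a complex in homological degrees $\leq \kappa - 2k$, where $\kappa$ depends only on $n$.
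\end{proposition}

\begin{proof}
The map $P\Omega^k \to \Omega^k$ is a split resolution with cone $Z\Omega^k$, and $P\Omega^k \simeq P$ by Lemma~\ref{lem:trivial}. The complex $Z$ lies in degrees $\leq 0$ and annihilates split diagrams, so the bound follows from Lemma~\ref{lem:bounds}(1).
\end{proof}

\subsection{The periodicity operator}

We apply Eisenbud's construction \cite{Eis} to the equivariant deformation of $B$. Let $\hat B$ be the arc algebra over $\Bbbk[u]$ defined by the relation $X^2 = HX + u$, where $\deg u = -4$. Put
\[
    \Lambda = B \otimes_\Bbbk B^{\mathrm{op}}, \qquad \hat\Lambda = \hat B \otimes_\Bbbk B^{\mathrm{op}}.
\]
Then $u$ is a central non-zero-divisor of $\hat\Lambda$, and $\hat\Lambda/u = \Lambda$.

Let $S$ be a split complex. Lift the terms of $\cF S$ to projective $\hat\Lambda$-modules $\hat S$, and lift the differential to a homogeneous map $\hat d$. Then $\hat d^2 = u\hat\chi$ for a unique map $\hat\chi$, which commutes with $\hat d$.

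\begin{definition}
The \textit{periodicity operator} $\chi \colon S \to S$ is the reduction of $\hat\chi$ modulo $u$. It is a chain map of bidegree $(2,4)$.
\end{definition}

If $\hat f$ lifts a chain map $f$ between split complexes, write $\hat d \hat f - \hat f \hat d = u \hat g$. Then $\hat\chi \hat f - \hat f \hat\chi = \hat d \hat g + \hat g \hat d$. So $\chi$ commutes with all chain maps up to homotopy, and in particular it is independent of the lift up to homotopy.

For the complex $E$, the lifted differential satisfies
\[
    (x_L - x_R)(x_L + x_R - H) = (x_L^2 - Hx_L) - (x_R^2 - Hx_R) = u.
\]
Hence $\chi$ maps each term of $E$ identically to the term two steps to its right, if there is one. For the stack $E^{\sqcup n}$ of $n$ copies of $E$, the differentials of different copies anticommute. So
\begin{equation}\label{eq:sum}
    \chi = \chi_1 + \cdots + \chi_n \quad \text{on } E^{\sqcup n},
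\end{equation}
where $\chi_i$ is the operator of the $i$-th copy.

\begin{proposition}\label{prop:inj}
Let $V$ be a complex of graded right $\Lambda$-modules supported in a finite set of bidegrees. There is a constant $\kappa$, depending only on $n$ and on this set, such that $\chi$ is injective on $\Hy^{h,q}(V \otimes_\Lambda \cF P)$ whenever $q < \frac32 h - \kappa$.
\end{proposition}

\begin{proof}
Equip $\hat P \oplus \hat P(-1,-4)$ with the differential
\[
    (z, z') \longmapsto (\hat d z + uz',\ -\hat\chi z - \hat d z').
\]
The map $(z,z') \mapsto z \bmod u$ is a surjection onto $\cF P$ with acyclic kernel. So this complex is a projective resolution of $B$ over $\hat\Lambda$. Modulo $u$ it is a shifted cone of $\chi$, and we obtain an exact sequence
\[
    \Hy^{h,q}(V \otimes^{L}_{\hat\Lambda} B) \longrightarrow \Hy^{h,q}(V \otimes_\Lambda \cF P) \xrightarrow{\ \chi\ } \Hy^{h+2,q+4}(V \otimes_\Lambda \cF P).
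\]
We show that the first group vanishes. By Lemma~\ref{lem:trivial} we may replace $B$ by $\cF(\Omega_{2n-1}^k \sqcup \one)$ for any $k$. Simplify $\Omega_{2n-1}^k$ as in Lemma~\ref{lem:bounds}, and consider its terms $D(h',q')$ one at a time. If $k$ is large compared with $|h|$, the terms of through-degree at least $2$ contribute only to homological degrees below $h$.

Suppose that $D$ has through-degree $1$. Then $D \sqcup \one$ has two through strands, and joining them on each side yields two matchings $a$ and $b$. Up to a shift, $\cF(D \sqcup \one) = Ba \otimes_A bB$, where $A$ acts by the dot at the last point. The corresponding dot makes $\hat Ba$ a free module over
\[
    \Bbbk[u,X]/(X^2 - HX - u) = \Bbbk[X].
\]
Hence there is a projective resolution over $\hat\Lambda$ of length one,
\[
    0 \longrightarrow \hat Ba \otimes_\Bbbk bB \xrightarrow{\,x_L - x_R\,} \hat Ba \otimes_\Bbbk bB \longrightarrow Ba \otimes_A bB \longrightarrow 0.
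\]
So the term $D(h',q')$ contributes only to bidegrees within a bounded distance of $(h',q')$, with a bound independent of $k$. Lemma~\ref{lem:bounds}(2) completes the proof.
\end{proof}

\section{Whitehead doubles of torus knots}\label{sec:wh}

\subsection{The cable tangle}

Double the braid $\sigma_1 \cdots \sigma_{n-1}$ along the blackboard framing. This gives a braid on $n$ \textit{ribbons}, and we orient the two edges of each ribbon oppositely. Concatenate it with a box containing a complex $Y$ on $2n$ strands, and close up all ribbons except the first. The result is a single long ribbon that passes through the box $n$ times, always from left to right.

Add a fixed number of full twists to this ribbon, chosen so that the tangle for $Y = \one$ is isotopic to $Q^{-1}$. Denote the resulting complex on two strands by $\cT(Y)$. Then $\cT(\Omega^k)$ is the double of the long knot $T_{n,kn+1}$ with framing $kn^2+1$. We write $\chi$ also for the operator $\cT(\chi)$ on $\cT(P)$.

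\begin{proposition}\label{prop:iota}
There is a chain map $\iota \colon E \to \cT(P)$ of bidegree $(0,0)$ such that:
\begin{enumerate}
\item $\chi \iota \simeq n\, \iota \chi$;
\item for every $k \geq 0$, the map $\iota_k = \cT(\pi_k)\iota$ satisfies $e \Cone(\iota_k) \simeq 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The tangle $\cT(e^{\sqcup n})$ is the long ribbon cut at $n$ places. Shrinking the pieces gives an equivalence $\cT(e^{\sqcup n}) \simeq e^n$, where the $i$-th cut along the ribbon corresponds to the $i$-th factor. Along an edge of the ribbon, crossings come in pairs. So this equivalence takes the dots $x_L, x_R$ at each cut to the dots $x_L, x_R$ of the corresponding factor, up to homotopy.

Filter $\cT(E^{\sqcup n})$ by the homological degree in $E^{\sqcup n}$, and replace every copy of $\cT(e^{\sqcup n})$ by $e^n$. Each graded piece now lies in a single homological degree. Hence the transferred differential and the transferred maps $\cT(\chi_i)$ have no components other than those induced on the graded pieces. We obtain
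\[
    \cT(E^{\sqcup n}) \simeq E^n,
\]
and, numbering the copies of $E$ along the ribbon, $\cT(\chi_i)$ corresponds to the operator $\chi_i$ of the $i$-th factor.

Let $\mu_i \colon E^n \to E$ be given by applying $\varepsilon$ to all factors except the $i$-th. These maps are homotopy equivalences, since $Z_2$ annihilates split complexes. They are homotopic to each other, since they all lift $\varepsilon^n \colon E^n \to \one$. Also $\mu_i \chi_i = \chi \mu_i$. So under $E^n \simeq E$, the sum $\chi_1 + \cdots + \chi_n$ corresponds to $n\chi$.

Let $\phi \colon E^{\sqcup n} \to P$ lift $\varepsilon^{\sqcup n}$, and define $\iota$ as the composite
\[
    E \simeq E^n \simeq \cT(E^{\sqcup n}) \xrightarrow{\cT(\phi)} \cT(P).
\]
Since $\chi\phi \simeq \phi\chi$, claim (1) follows from \eqref{eq:sum}.

For (2), consider $e\,\cT(Z\Omega^k)$. The right half of $e$ caps off one end of the ribbon, and we pull this cap along the ribbon. Outside the box this is an isotopy. By \eqref{eq:Zcup} and \eqref{eq:Ocup}, each passage through the box replaces $Z_m\Omega_m^k$ by $Z_{m-2}\Omega_{m-2}^k$. After $n$ passages the box contains $Z_0 \simeq 0$. Hence $e\,\cT(Z\Omega^k) \simeq 0$ for all $k \geq 0$.

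The same argument applies to $\Cone(\varepsilon^{\sqcup n})$, because $\varepsilon$ becomes an equivalence when composed with a turnback. Thus the functor $e\,\cT(-)$ turns $\pi_k$, $P \to \one$ and $\varepsilon^{\sqcup n}$ into equivalences. It therefore does the same to $\phi$, which proves (2).
\end{proof}

\begin{lemma}\label{lem:cone}
$Q^{j+1}\cT(\Omega^k) \simeq \Cone\bigl(\iota_k|_{E_j} \colon E_j \to \cT(\Omega^k)\bigr)(2j+2,\, 4j+4)$.
\end{lemma}

\begin{proof}
By \eqref{eq:twist}, the left side is the shifted cone of $\varepsilon \cdot 1 \colon E_j \cT(\Omega^k) \to \cT(\Omega^k)$. By Proposition~\ref{prop:iota}(2), the map $1 \cdot \iota_k \colon E_j E \to E_j \cT(\Omega^k)$ is an equivalence. The composite of these two maps is the restriction of $\iota_k \mu_2$ to $E_jE \subset E^2$. It is homotopic to the restriction of $\iota_k \mu_1$, and $\mu_1$ restricts to an equivalence $E_j E \to E_j$.
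\end{proof}

\subsection{The clasp}

For a complex $Y$ on two strands, let $\cl(Y)$ be the complex of free $A$-modules obtained by closing $Y$ with a positive Whitehead clasp. The base point is an endpoint of $Y$. The closure of $Q^{j+1}\cT(\Omega^k)$ is the knot
\[
    K_{j,k} = W_{kn^2-j}(T_{n,kn+1}).
\]
The clasp is a rotated copy of $Q$, and we replace it once and for all by its complex \eqref{eq:twist}. In $\cl(e)$, the first two terms of this complex each close up to a single circle. The map between them is a difference of two dots on that circle, so it is zero. Hence $\cl(e)$ is the direct sum of a complex in homological degrees $1, 2$ and of a copy of $A$ generated in bidegree $(0,2)$. On this copy, both $x_L$ and $x_R$ act as $X$.

These copies of $A$ form a direct summand of $\cl(E)$. It has generators $g_i$ $(i \geq 0)$ of bidegree $(-i, 1-2i)$, with
\begin{equation}\label{eq:g}
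    dg_{2i+2} = y\,g_{2i+1}, \qquad dg_{2i+1} = 0, \qquad \chi g_{i+2} = g_i.
\end{equation}
Put $\cX = \cl\cT(P)$ and $\cX_k = \cl\cT(\Omega^k)$.

\begin{definition}
Let $R$ be a commutative $A$-algebra. We denote by $I_j(R)$ the annihilator of the class of $\iota g_{2j+1}$ in $\Hy(\cX \otimes_A R)$, and by $I_{j,k}(R)$ the annihilator of the class of $\iota_k g_{2j+1}$ in $\Hy(\cX_k \otimes_A R)$.
\end{definition}

\begin{lemma}\label{lem:ideal}
There is an $A$-linear homogeneous chain map $\lambda \colon C(K_{j,k}) \to A$ that sends elements of bidegree $(0,3)$ to integers. For every $R$, its values on the degree $0$ cycles of $C(K_{j,k}) \otimes_A R$ form the ideal $I_{j,k}(R)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cone}, $C(K_{j,k})$ is equivalent to the shifted cone of $\iota_k \colon \cl(E_j) \to \cX_k$. The term of lowest homological degree in $\cl(E_j)$ is $Ag_{2j+1}$, and in the shifted cone $g_{2j+1}$ has bidegree $(0,3)$. Let $\lambda$ be the coefficient of $g_{2j+1}$. An element $(a g_{2j+1}, z)$ of degree $0$ is a cycle exactly when $a\,\iota_k g_{2j+1} + dz = 0$.
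\end{proof}

\begin{proposition}\label{prop:ideals}
There is an integer $\kappa \geq 0$, depending only on $n$, such that the following hold for every $R$.
\begin{enumerate}
\item $I_j(R) \subset I_{j,k}(R)$, with equality when $k \geq j + \kappa$.
\item $y \in I_j(R)$ for all $j$, and $I_0(R) = yR$.
\item $n I_{j+1}(R) \subset I_j(R)$.
\item Suppose that $y$ is a non-zero-divisor of $R$ and that $j > \kappa$. If $a \in R$ satisfies $n^{j-\kappa} a \in yR$, then $a \in I_j(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarging $\kappa$ weakens each statement, so we may choose it separately for (1) and (4).

(1) The inclusion holds because $\iota_k$ factors through $\iota$. By Proposition~\ref{prop:approx}, the cone of $\cX \to \cX_k$ is equivalent to a complex in homological degrees at most $-2k$ plus a constant. So for $k - j$ larger than a constant, this map is injective on $\Hy^{-2j-1}$ with any coefficients.

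(2) The first claim follows from \eqref{eq:g}. The knot $K_{0,0}$ is trivial, so $C(K_{0,0}) \simeq A$, generated in quantum degree $1$. The map $\lambda$ sends this generator to an element $z \in A$ of the same degree as $y$, and $I_{0,0}(R) = zR$. Taking $R = A$, we see that $y$ is an integer multiple of $z$. Hence $z = \pm y$, and $I_0(R) \subset I_{0,0}(R) = yR$.

(3) By Proposition~\ref{prop:iota}(1) and \eqref{eq:g}, the operator $\chi$ maps the class of $\iota g_{2j+3}$ to $n$ times the class of $\iota g_{2j+1}$.

(4) We have $\cX = V \otimes_\Lambda \cF P$, where $V$ is the sum of the complexes $\cl\cT(a\bar b)$ over all pairs of matchings, suitably shifted. This is a bounded complex of finitely generated free $A$-modules. Since $A/yA = \ZZ[X]/(X^2)$, the quotients $V/(N,y)V$ for all $N \in \ZZ$ are supported in one finite set of bidegrees.

By \eqref{eq:g}, the chain $\iota g_{2i}$ defines a class
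\[
    \gamma_i \in \Hy^{-2i,\,1-4i}\bigl(\cX/(N,y)\cX\bigr),
\]
and $\chi\gamma_{i+1} = n\gamma_i$. By Proposition~\ref{prop:inj} there is an integer $\kappa \geq 0$, independent of $N$, such that $\chi$ is injective in bidegree $(-2i, 1-4i)$ for all $i > \kappa + 1$. Take $N = n^{j-\kappa}$. Then
\[
    \chi^{j-\kappa}\gamma_{j+1} = N\gamma_{\kappa+1} = 0,
\]
and hence $\gamma_{j+1} = 0$. Thus $\iota g_{2j+2} = dz + Nz' + yz''$ for some chains $z, z', z''$ of $\cX$. Applying $d$ gives
\[
    y\,\iota g_{2j+1} = N\,dz' + y\,dz''.
\]
Suppose that $Na = ya'$. Multiply this equation by $a$, and cancel $y$ in the free module $\cX \otimes_A R$. We get $a\,\iota g_{2j+1} = d(a'z' + az'')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Make $\cO$ an $A$-algebra by $X \mapsto 0$ and $H \mapsto c$, so that $y \mapsto -c$. The map $\lambda$ of Lemma~\ref{lem:ideal} induces a map $\Cr(K_{j,k}) \to \Bbbk$. By Proposition~\ref{prop:ideals}(1) and (2), it takes the value $H$ on a cycle. So Lemma~\ref{lem:lambda} applies with $\ell = 2$, and
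\begin{equation}\label{eq:value}
    \ssr_v(K_{j,k}) = 2 - 2v\bigl(I_j(\cO)\bigr) \qquad (j \geq 0,\ k \geq j + \kappa).
\end{equation}
By Proposition~\ref{prop:ideals}(2) and (3), $n^j I_j(\cO) \subset c\cO$. Hence $v(I_j(\cO)) \geq \max\{0, 1 - jv(n)\}$.

For the other bound, let $j > \kappa$. If $(j-\kappa)v(n) \geq 1$, apply Proposition~\ref{prop:ideals}(4) with $a = 1$. Otherwise apply it with $a = c/n^{j-\kappa}$. In both cases $v(I_j(\cO)) \leq \max\{0, 1 - (j-\kappa)v(n)\}$.
\end{proof}

\subsection{Linear independence}

For given $n$, put $K_j = K_{j,j+\kappa}$. By \eqref{eq:value} and Proposition~\ref{prop:ideals}, for all $j \geq 0$ we have
\begin{equation}\label{eq:steps}
    \ssr_v(K_0) = 0, \qquad 0 \leq \ssr_v(K_j) \leq 2, \qquad \ssr_v(K_{j+1}) \leq \ssr_v(K_j) + 2v(n).
\end{equation}
In particular, $\ssr_v(K_j) = 0$ for all $j$ when $v(n) = 0$.

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
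(1) Let $n$ be the product of the primes in $\Sigma$. For the $H$-adic valuation of $F(H)$, we have $v(n) = \infty$ if $\operatorname{char} F \in \Sigma$, and $v(n) = 0$ otherwise. So by Theorem~\ref{thm:estimate}, the knot $K_{\kappa+1}$ has the required invariants. It is a non-trivial Whitehead double and hence has genus one.

The displayed homomorphism is well defined by Remark~\ref{rem:class}. It sends $T_{2,3}$ and the knots for $\Sigma = \{p\}$ to the standard basis. So it is onto, and it splits because its target is free.

(2) Take $n = p$, and suppose that $\ssr_{p,t}$ is a linear combination of Rasmussen invariants. Those of characteristic other than $p$ vanish on all $K_j$. Hence $\ssr_{p,t}(K_j) = a\, s^{\FF_p}(K_j)$ for a constant $a$. For large $j$ both invariants equal $2$, so $a = 1$. Then the sequence $\ssr_{p,t}(K_j)$ takes only the values $0$ and $2$, and it passes from $0$ to $2$. This contradicts \eqref{eq:steps}, since $t < 1$.

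(3) Let $\kappa$ be the constant for $n = p$, and put $N_p = \kappa + 2$ and $t_m = 1/(mN_p)$. Suppose we are given a linear relation. Fix $p$, let $a_m$ be the coefficient of $\ssr_{p,t_m}$, and evaluate on the knots $K_j$ for $n = p$ and $j > \kappa$. The invariant $s^\QQ$ and the invariants belonging to other primes vanish on them. All $\ssr_{p,t}$ with $t \geq 1$ take the value $2$, and for very large $j$ so does every $\ssr_{p,t_m}$ that occurs. Subtracting the relation for such a large $j$ gives
\[
    \sum_m a_m \bigl(2 - \ssr_{p,t_m}(K_j)\bigr) = 0 \qquad \text{for all } j > \kappa.
\]
Suppose that $m$ is the largest index with $a_m \neq 0$, and take $j = mN_p - 1$. Then $jt_m < 1$, while $(j-\kappa)t_l \geq 1$ for all $l < m$. By Theorem~\ref{thm:estimate}, the $m$-th term of the sum is non-zero and all the others vanish. This is a contradiction.
\end{proof}

\section{The unreduced counterparts}\label{sec:unred}

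The invariant of \cite{Sano} for the pair $(\ZZ,p)$ is
\[
    \ssu_p(K) = 2d_p(D) + w(D) - r(D) + 1,
\]
where $d_p(D)$ is the $p$-divisibility of $\alpha(D)$ in the homology of $C_p(D)$ modulo torsion. Replacing $\ZZ$ by $\ZZ_{(p)}$ does not change it.

\begin{proof}[Proof of Theorem~\ref{thm:unred}]
Take $n = p$ and $R = \ZZ_{(p)}[X]/(X^2 - pX)$, with $H \mapsto p$. Since $y^2 = p^2$, the element $y$ is a non-zero-divisor. Since $p$ is odd, $R/yR \cong \ZZ/p^2$. By Proposition~\ref{prop:ideals}, $I_0(R) = yR$, and $I_j(R) = R$ for large $j$. Let $j$ be the first index with $I_j(R) \neq yR$. Then $pI_j(R) \subset yR$, and so
\[
    I_j(R) = (y, p) = \ZZ_{(p)}X \oplus \ZZ_{(p)}(X - p).
\]
This is a direct sum of eigenspaces of $X$.

Let $D$ be a diagram of $K = K_j$, and let $M$ be the degree $0$ homology of $C(D) \otimes_A R$ modulo torsion. It is free of rank two over $\ZZ_{(p)}$. By Lemma~\ref{lem:ideal} it surjects $R$-linearly onto $I_j(R)$, so $M \cong I_j(R)$. Therefore $M$ has a basis $\zeta_\alpha, \zeta_\beta$ such that $\alpha(D) = p^{d_p(D)}\zeta_\alpha$ and $\beta(D)$ is a non-zero multiple of $\zeta_\beta$.

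By Proposition~\ref{prop:lee}(4), the corresponding module for $D^*$ is the dual of $M$. The class $\alpha(D^*)$ takes the values $\pm p^{r(D) - d_p(D)}$ and $0$ on $\zeta_\alpha$ and $\zeta_\beta$. Hence $d_p(D) + d_p(D^*) = r(D)$. Since $w(D^*) = -w(D)$ and $r(D^*) = r(D)$, we obtain $\ssu_p(K) + \ssu_p(K^*) = 2$.
\end{proof}

\begin{remark}\label{rem:links}
In \cite{SS} the invariant $\ssr_c$ is defined for pointed links, and $\ssu_c(K) = \ssr_c(K_+) + 1$, where $K_+$ is the split union of $K$ with a pointed unknot. For the pair $(\FF_p[H], H)$, the left side is $s^{\FF_p}(K)$, which changes sign under mirroring. So for every odd $p$, the link invariants of the pairs $(\ZZ,p)$ and $(\FF_p[H],H)$ differ on $K_+$ or on $(K^*)_+$, where $K$ is the knot of Theorem~\ref{thm:unred}.
\end{remark}

\section{Questions}\label{sec:questions}

Sano and Sato ask whether $\ssr_p = s^{\FF_p}$ on knots, and whether $\ssr_c = \ssr_p$ whenever $c$ divides $p$. By Theorem~\ref{thm:family}, both are instances of the following question.

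\begin{question}
Is $t \mapsto \ssr_{p,t}(K)$ constant on $[1,\infty]$ for every knot $K$?
\end{question}

Theorem~\ref{thm:indep}(2) shows that $1$ cannot be replaced by a smaller number, and Remark~\ref{rem:links} shows that the analogue for links fails for all odd $p$. We have not been able to decide the question for knots.

\begin{question}
Does Theorem~\ref{thm:estimate} hold with $\kappa = 0$?
\end{question}

A positive answer would determine $\ssr_v$ exactly on these knots, and would give $N_p = 1$ in Theorem~\ref{thm:indep}(3) for the invariants with $m \geq 2$.

\end{document}
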